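\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Qlbar}{\overline{\mathbb{Q}}_{\ell}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\dt}{dt}
\DeclareMathOperator{\KS}{KS}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Nm}{N}

\newtheorem{theo}[subsubsection]{Theorem}
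\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lemm}[subsubsection]{Lemma}
\newtheorem{coro}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[subsubsection]{Definition}
\newtheorem{rema}[subsubsection]{Remark}
\newtheorem{nota}[subsubsection]{Notation}
\newtheorem{cons}[subsubsection]{Construction}
\numberwithin{equation}{subsubsection}

\begin{document}

\title[Lisse sheaves of rank two with small denominators]{Lisse sheaves of rank two with small denominators come from curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over a finite field and in dimension greater than one, it is not known whether irreducible lisse sheaves have geometric origin, nor whether they have companions on normal varieties. We treat these problems for sheaves of rank two whose adjoint Frobenius traces have denominators of norm smaller than the square of the size of the residue field. The trace field is arbitrary. We prove that on a proper normal variety such a sheaf, if its geometric monodromy group contains $\SL_2$, is pulled back from an orbifold curve. The bound on the denominators is sharp. The curve is obtained by comparing the Weil bound with the ramification of the Igusa tower of a crystalline companion.
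\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
An irreducible lisse sheaf on a variety $X_0$ over $\Fq$ is expected to be, up to a twist, a piece of the cohomology of a family of varieties. This expectation lies behind Deligne's companions conjecture, \cite[Conjecture 1.2.10]{Weil2}, and behind the independence of $\ell$ of monodromy groups, proven in \cite{DAd} for lisse sheaves and overconvergent $F$-isocrystals on smooth varieties. On a curve it is a theorem of L.~Lafforgue, \cite{Laf}. In higher dimension two basic problems remain open (see \cite{Esn}).
\begin{itemize}
\item[(A)] Does every irreducible lisse sheaf on a smooth variety have geometric origin?
\item[(B)] Do companions exist on normal varieties, as in Deligne's original statement?
\end{itemize}
Companions on smooth varieties were constructed by restricting the sheaf to the curves in $X_0$, \cite{Dri}, \cite{AE}, \cite{Ked2}. This method controls Frobenius polynomials, but it does not produce varieties over $X_0$ and it does not control the local fundamental group of a singular point. Both problems disappear for a sheaf which is pulled back from a curve. We show that in rank two a condition on the Frobenius polynomials forces a map to a curve to exist.

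\subsection{Main results}
Let $\calE_0$ be a lisse $\Qlbar$-sheaf of rank two on $X_0$. For a closed point $x$, let $q_x$ be the size of its residue field, let $\alpha_x,\alpha'_x$ be the Frobenius eigenvalues at $x$, and put
$$\tau_x:=(\alpha_x+\alpha'_x)^2/\alpha_x\alpha'_x .$$
Thus $\tau_x-1$ is the trace of Frobenius on the adjoint sheaf. For an element $a$ of a number field $E$, write $\mathfrak{d}_E(a):=\{c\in\calO_E\mid ca\in\calO_E\}$ for its denominator.

\begin{defi}\label{small:d}
The sheaf $\calE_0$ has \textit{small denominators} if there is a number field $E\subseteq\Qlbar$ containing all the $\tau_x$ such that
$$\Nm\mathfrak{d}_E(\tau_x)<q_x^{2}\quad\textrm{for every closed point }x.$$
\end{defi}

There is no condition on the degree of $E$. The sheaves of rank two on the good reductions of Shimura curves, over any totally real field, are the model examples. By Lafforgue's bound on slopes (Theorem \ref{known:t}), the condition is automatic for an irreducible sheaf on a normal variety when the $\tau_x$ are rational.

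\begin{theo}\label{main:t}
Let $X_0$ be a proper normal geometrically connected variety over $\Fq$. Let $\calE_0$ be a lisse sheaf of rank two on $X_0$ with small denominators, whose geometric monodromy group contains $\SL_2$. There exist a smooth projective curve $C_0$ with an action of a finite group $\Gamma$, a morphism $f_0:X_0\to[C_0/\Gamma]$, and a lisse sheaf $\calG_0$ on the stack $[C_0/\Gamma]$ such that $\calE_0\simeq f_0^*\calG_0$.
\end{theo}

The theorem becomes false if one allows equality in Definition \ref{small:d} (Remark \ref{sharp:r}). It has the following consequences for (A) and (B). Geometric origin is defined in \S\ref{conv:ss}.

\begin{coro}\label{origin:c}
On a smooth geometrically connected variety over $\Fq$ of any dimension, every irreducible lisse sheaf of rank two with small denominators has geometric origin.
\end{coro}

\begin{coro}\label{companions:c}
Let $X_0$ and $\calE_0$ be as in Theorem \ref{main:t}, and suppose that $\det\calE_0$ has finite order. Then $\calE_0$ has a lisse companion on $X_0$ for every prime $\ell'\neq p$ and every embedding $\Qbar\hookrightarrow\Qbar_{\ell'}$.
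\end{coro}

These results do not settle (A) or (B) in general. We prove nothing in rank at least three, nor in rank two for larger denominators.

Let us explain the proof when $X_0$ is a smooth projective surface. One crystalline companion of $\calE_0$ comes from a $p$-divisible group of dimension one. Its supersingular locus supports a nef divisor $H$ with $H^2=0$, and we have to prove that a multiple of $H$ moves. This is false for general nef divisors over finite fields, \cite{Tot}. It is even false for the partial Hasse divisors of the surfaces in Remark \ref{sharp:r} at split primes, so that the $p$-divisible group alone is not enough. We use the archimedean bound on the Frobenius traces.

Over a field with $Q$ elements the surface has about $Q^2$ points, but only $O(Q^{1/2})$ traces are available. The Frobenius elements are therefore badly distributed in the Igusa tower, and some character sums must be large. On the other hand, since $H^2=0$, the Euler characteristic of an Igusa character grows at most linearly with its conductor. The large sums cannot come from $H^2_c$, and we find wildly ramified characters with $H^1_c\neq0$. The Albanese map of the corresponding cover gives the curve.

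\subsection{Relations with previous works}
Over the complex numbers, Corlette and Simpson proved that a Zariski-dense local system of rank two on a smooth projective variety comes from an orbifold curve or from a polydisk Shimura stack, \cite{CS}. Krishnamoorthy and P\'al conjectured that over a finite field sheaves of rank two come from abelian schemes, \cite{KP1}. They proved this when the monodromy at infinity is infinite, \cite{KP2}, and that case of Corollary \ref{origin:c} is their theorem. On projective varieties, their Lefschetz theorem in \cite{KP1} takes as an input an abelian scheme on an ample curve. Theorem \ref{main:t} needs no such input. For earlier work on (B), see \cite{Zheng} and \cite{DAd2}.

Several steps below use known ideas. The descent of coefficients in \S\ref{slopes:ss} follows \cite{KP1}, Lemma \ref{ordinary-curve:l} is close to \cite{Kos}, and the Frobenius descent of Lemma \ref{KS:l} appears in \cite{Xia}. Lemma \ref{Igusa:l} goes back to Igusa and Gross, \cite{Igu}, \cite{Gro}. Reading Frobenius traces in the Igusa tower is familiar from the Lang--Trotter problem, \cite{KatzLT}, and the passage from $H^1$ of sheaves of rank one to fibrations is modelled on \cite{Bea}. The new step is the use of the counting argument to prove that $H^1_c$ does not vanish.

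\subsection{The structure of the article}
In \S\ref{fib:s} we prove the lemmas which reduce Theorem \ref{main:t} to smooth projective surfaces. In \S\ref{pdiv:s} we construct the $p$-divisible group and describe it near the supersingular locus. In \S\ref{igusa:s} we estimate the cohomology of the Igusa characters and construct the fibration. The main results are deduced in \S\ref{proofs:s}.

\section{Notation and conventions}

\subsection{Lisse sheaves}\label{conv:ss}
We fix an algebraic closure $\F$ of $\Fq$, a prime $\ell$ different from the characteristic $p$, and embeddings $\Qbar\subseteq\Qlbar\simeq\mathbb{C}$. Objects over $\Fq$ carry a subscript $_0$, which is dropped after base change to $\F$. Lisse sheaves over $\Fq$ are Weil lisse $\Qlbar$-sheaves. A \textit{twist} is a tensor product with an object of rank one coming from $\Spec\Fq$. We often denote a sheaf and its pullbacks by the same letter. We say that $\calE_0$ has \textit{geometric origin} if, over a dense open subset of $X$, the sheaf $\calE$ is a subquotient of $\bigoplus_iR^ig_*\Qlbar$ for a smooth proper morphism $g$.

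\begin{theo}\label{known:t}
Let $\calE_0$ be an irreducible lisse sheaf with determinant of finite order on a normal connected variety $X_0$.
\begin{itemize}
\item[(i)] The sheaf $\calE_0$ is \'etale and pure of weight $0$. Its Frobenius polynomials have coefficients in one number field and their roots are units away from $p$. In rank two, a root $\alpha$ at $x$ satisfies $|v(\alpha)|\le v(q_x)/2$ for every place $v\mid p$.
\item[(ii)] If $X_0$ is smooth, then $\calE_0$ has a companion for every prime $\ell'$, including $\ell'=p$, and every embedding $\Qbar\hookrightarrow\Qbar_{\ell'}$.
\end{itemize}
\end{theo}

Part (i) is \cite[Proposition VII.7]{Laf} together with \cite{DelFin}. Part (ii) is proven in \cite{Dri} for $\ell'\ne p$ and in \cite[Theorem 0.1.1]{Ked2} for $\ell'=p$. We also use the following facts, collected for smooth varieties in \cite[\S3.4--3.6]{DAd}; for lisse sheaves on normal varieties see \cite{Weil2}. An object of rank one is a twist of an object of finite order. A pure object is geometrically semi-simple, and the neutral component of its geometric monodromy group is semi-simple. On a smooth variety, an irreducible object is determined by its Frobenius polynomials, and any object compatible with it is irreducible.

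The numbers $\tau_x$ do not change under twists. If $x'$ is a point of degree $n$ over $x$, then $\tau_{x'}$ is a monic integral polynomial of degree $n$ in $\tau_x$, hence $\mathfrak d_E(\tau_{x'})=\mathfrak d_E(\tau_x)^n$. Having small denominators is therefore preserved by twists, pullbacks and finite extensions of $\Fq$.

\subsection{\texorpdfstring{$F$}{F}-isocrystals and conductors}
Our $F$-isocrystals are convergent and relative to the absolute Frobenius, so that they form a $\Q_p$-linear category. An $F$-isocrystal \textit{with coefficients in} a finite extension $L/\Q_p$ is one with an action of $L$. On a smooth proper variety, letting $L$ grow gives the category in which $p$-adic companions live, \cite[\S1.4]{Abe}. The slopes at $x$ are the numbers $v(\alpha)/v(q_x)$, for $\alpha$ a Frobenius eigenvalue. For the specialization theorem, the slope filtration and the description of unit-root objects by $p$-adic representations, see \cite{KatzSlope} and \cite{KedNotes}.

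For a character of the Galois group of a henselian discretely valued field, $\Sw$ is its Swan conductor, in the sense of \cite{Kato89} if the residue field is imperfect. For a representation of the Galois group of $k((t))$, with $k$ algebraically closed, $\dt$ is the sum of its Swan conductor and its rank.

\section{Fibrations}\label{fib:s}

In this section $X$ is a connected normal proper variety over $\F$, and $\calE$ is a lisse sheaf on $X$ such that the image of $\pi_1(X)$ is infinite and torsion-free. This assumption is inherited by dominant pullbacks, because a dominant morphism to a normal variety has open image on fundamental groups.

\subsection{Descent to a curve}

\begin{defi}
An \textit{$\calE$-fibration} on $X$ is a morphism $f:X\to C$ to a smooth projective curve such that $f_*\calO_X=\calO_C$ and $\calE$ is the pullback of a lisse sheaf on $C$.
\end{defi}

\begin{lemm}\label{fib:l}\
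\begin{itemize}
\item[(i)] An $\calE$-fibration contracts an integral curve if and only if $\calE$ is trivial on its normalization. It is unique up to a unique isomorphism.
\item[(ii)] Let $f:X\to C$ be a morphism to a smooth projective curve with $f_*\calO_X=\calO_C$. If $\calE$ has finite monodromy on the geometric generic fibre, then $f$ is an $\calE$-fibration.
\end{itemize}
\end{lemm}
\begin{proof}
The monodromy is trivial on a contracted curve and infinite on a curve which dominates $C$. Any two points of a fibre are joined by a chain of curves in that fibre. Thus each of two $\calE$-fibrations is constant on the fibres of the other, and factors through it. This proves (i).

In (ii), let $\eta$ be the generic point of $C$. The monodromy on $X_{\overline\eta}$ is finite and torsion-free, hence trivial. The representation of $\pi_1(X_\eta)$ then comes from a representation $\rho$ of the Galois group of $\eta$. The pullback of $\rho$ to the normalization of a curve in $X$ dominating $C$ is unramified, so that every inertia group has finite image under $\rho$. This image is torsion-free, hence $\rho$ defines a lisse sheaf $\calG$ on $C$. Since $X$ is normal, $\pi_1(X_\eta)$ surjects onto $\pi_1(X)$, and $\calE\simeq f^*\calG$.
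\end{proof}

\subsection{Reduction to surfaces}

\begin{lemm}\label{alteration:l}
Let $g:Y\to X$ be a surjective generically finite morphism, with $Y$ connected, normal and proper. If $Y$ has an $\calE$-fibration, so does $X$.
\end{lemm}
\begin{proof}
Let $f:Y\to C$ be the fibration. By Lemma \ref{fib:l}.(i) it contracts the curves contracted by $g$, so we may replace $g$ by the finite part of its Stein factorization. Passing to a further finite cover and to the Stein factorization of its map to $C$, we may assume that $\F(Y)/\F(X)$ is a normal extension. By uniqueness, $\Gamma:=\Aut(Y/X)$ acts on $C$, and we get $Y/\Gamma\to C/\Gamma$. The map $Y/\Gamma\to X$ is finite and purely inseparable. Composing with a power of Frobenius, we obtain a surjection $X\to C':=(C/\Gamma)^{(p^n)}$.

Over the separable closure of $\F(C')$, the connected components of its generic fibre are normal. They are dominated by geometric generic fibres of $f$, so $\calE$ has finite monodromy on them. We apply Lemma \ref{fib:l}.(ii) to the Stein factorization of $X\to C'$.
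\end{proof}

\begin{lemm}\label{lefschetz:l}
Suppose that $X$ is smooth and projective, and let $S\subseteq X$ be a smooth surface which is an iterated smooth hyperplane section. If $S$ has an $\calE$-fibration, so does $X$.
\end{lemm}
\begin{proof}
Let $f:S\to C$ be the fibration. The curve $C$ has positive genus, so we embed it in its Jacobian. By Grothendieck's Lefschetz theorem $\pi_1(S)=\pi_1(X)$, hence $\Alb S\to\Alb X$ is an isogeny. Write it as a purely inseparable isogeny followed by an \'etale isogeny $A\to\Alb X$. The pullback of the latter to $X$ splits over $S$, hence over $X$. By the universal property, $A=\Alb X$.

It follows that for some $n$ the map $S\to C\to C^{(p^n)}$ extends to $g:X\to\Jac C^{(p^n)}$. Let $\theta$ be the pullback by $g$ of an ample class. Since $\theta^2\cdot S=0$, the image of $g$ is a curve, hence it is $C^{(p^n)}$. The sheaf on $C$ descends to a sheaf $\calG$ on $C^{(p^n)}$, and $\calE\simeq g^*\calG$ because this holds on $S$. We take the Stein factorization of $g$.
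\end{proof}

\section{The \texorpdfstring{$p$}{p}-divisible group}\label{pdiv:s}

\subsection{Slopes}\label{slopes:ss}

\begin{nota}\label{surface:n}
In \S\ref{pdiv:s} and \S\ref{igusa:s}, $Y_0$ is a smooth projective geometrically connected surface and $\calE_0$ is a lisse sheaf of rank two on $Y_0$, with small denominators with respect to $E$. We suppose that the geometric monodromy group contains $\SL_2$ and that the image of $\pi_1(Y)$ is torsion-free. Our aim is to construct an $\calE$-fibration on $Y$. For this we may twist $\calE_0$, enlarge $\Fq$ and, by Lemma \ref{alteration:l}, replace $Y$ by a finite \'etale cover or a blow-up.
\end{nota}

\begin{lemm}
We may assume that $\det\calE_0$ is trivial and that all the Frobenius traces $a_x$ of $\calE_0$ lie in $E$.
\end{lemm}
\begin{proof}
A twist and a finite \'etale cover make the determinant trivial. For $\sigma\in\Gal(\Qbar/E)$, let ${}^\sigma\calE_0$ be the $\ell$-adic companion with traces $\sigma(a_x)$. There are finitely many of these. The adjoint sheaves of $\calE_0$ and ${}^\sigma\calE_0$ have the same traces, so they are isomorphic. The normalizer of $\mathrm{SO}_3$ in $\mathrm{GL}_3$ is $\mathbb{G}_m\cdot\mathrm{SO}_3$, hence the two projective representations are conjugate in $\mathrm{PGL}_2=\mathrm{SO}_3$. Thus ${}^\sigma\calE_0\simeq\calE_0\otimes\eta_\sigma$ with $\eta_\sigma^2=1$. We pass to a cover which kills all the $\eta_\sigma$.
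\end{proof}

\begin{prop}\label{slopes:p}
After enlarging $\Fq$, there is a place $v\mid p$ of $E$, of degree $d=[E_v:\Q_p]$, with the following properties.
\begin{itemize}
\item[(i)] Every $a_x$ is integral at the finite places other than $v$, and $v(a_x)\ge -v(q_x)/2d$.
\item[(ii)] A twist of the $v$-adic companion of $\calE_0$ descends to an $F$-isocrystal $\calN_0$ of rank two with coefficients in $E_v$. Its slopes are $(0,1/d)$ on a dense open subset $U_0$ and $(1/2d,1/2d)$ on the complement $D_0$.
\end{itemize}
\end{prop}
\begin{proof}
For every $v\mid p$, let $\calM_v$ be a $p$-adic companion attached to $v$. Its slopes at $x$ are $\pm s_v(x)/2$, with $s_v(x)\geq0$. By the specialization theorem, $s_v(x)$ takes its largest value $s_v$ on a dense open subset. Choose a closed point $y$ in all these subsets, and enlarge $\Fq$ to make it rational. With $d_v:=[E_v:\Q_p]$ we have $\Nm\mathfrak d_E(\tau_y)=q^{\sum d_vs_v}$, hence
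$$\sum_{v\mid p}d_vs_v<2 .$$

Suppose that $s_v>0$. The two eigenvalues at $y$ have distinct valuations, so they lie in $E_v$. Let $\calM$ be the twist of $\calM_v$ by the inverse of the one of smaller valuation. It has slopes $(0,s_v)$ at $y$ and Frobenius polynomials in $E_v[T]$. Suppose it has coefficients in a finite Galois extension $L/E_v$. All its Galois conjugates are isomorphic to it. Therefore, if $\calN_0$ is an irreducible subobject of $\calM$ viewed with coefficients in $E_v$, we have $\calN_0\otimes_{E_v}L\simeq\calM^{\oplus m}$ for some $m$, and $\End(\calN_0)$ is a division algebra of dimension $m^2$ over $E_v$. This algebra acts on the Galois representation attached to the unit-root part of the fibre of $\calN_0$ at $y$, which has dimension $m$ over $E_v$. Thus $m=1$.

Forgetting the coefficients, $\calN_0$ has slopes $0$ and $s_v$ at $y$, each with multiplicity $d_v$. Newton polygons have integral vertices, hence $d_vs_v\in\Z$. So at most one $s_v$ is non-zero, and it is then $1/d_v$. If all the $s_v$ were zero, the $a_x$ would be integers of $E$ with all conjugates bounded by $2$. They would be finite in number, which by Chebotarev's theorem is impossible when the monodromy group contains $\SL_2$. This gives $v$ and proves (i).

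At any point the slopes of $\calN_0$ are $(\mu,1/d-\mu)$ with $0\le\mu\le1/2d$. If $\mu<1/2d$, then $d\mu$ is an integer, so $\mu=0$. This proves (ii).
\end{proof}

We write $O$ for the ring of integers of $E_v$, $\pi$ for a uniformizer, and $r=p^f$ for the size of the residue field.

\begin{lemm}\label{ordinary-curve:l}
If a smooth proper connected curve $B$ over $\F$ maps to $U$, then $\calE$ is trivial on $B$. In particular, $D$ is not empty.
\end{lemm}
\begin{proof}
Descend $B\to U$ to a finite field. The pullback of $\calN_0$ to $B_0$ has two distinct constant slopes, so it is reducible. As $B_0$ is proper, it is reducible as an overconvergent $F$-isocrystal. Hence the pullback of $\calE_0$ is reducible as well. Being pure, it is geometrically a sum of two characters of finite order, and these are trivial because the monodromy is torsion-free. If $D$ were empty we could take for $B$ a hyperplane section, whose fundamental group surjects onto $\pi_1(Y)$.
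\end{proof}

\subsection{Construction of the group}

\begin{prop}\label{pdiv:p}
There is a $p$-divisible group $G$ on $Y$ with an action of $O$ whose rational contravariant Dieudonn\'e crystal is $\calN$. It has dimension $1$ and height $2d$.
\end{prop}
\begin{proof}
An $F$-isocrystal with slopes in $[0,1]$ on a smooth variety comes from a Dieudonn\'e crystal outside a closed subset of codimension two, \cite[\S5]{KP1}. On local formal lifts of $Y$, replace this lattice by the reflexive hull of its $O$-span. We get an $O$-stable Dieudonn\'e crystal outside a finite set of points. By de Jong's equivalence \cite{dJ95}, it comes from a $p$-divisible group $G$ with an action of $O$. The dimension and the height are read from the slopes. It remains to extend $G$ over a missing point $y$.

Let $\Spec R_0$ be an affine neighbourhood of $y$ with no other missing point, and let $\mathfrak A$ be a smooth formal lift of $R_0$. Over the localization at a regular parameter of a regular local ring of dimension three, finite projective modules are free (Gabber's theorem, \cite{Swan}). After shrinking, the $\mathfrak A[1/p]$-module attached to $\calN$ is therefore free. Let $R$ be the perfection of $R_0$. The value of $\calN$ on $R$ is $W(R)[1/p]^{2d}$, with operators $F$ and $V$.

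Finite projective lattices in this module are parametrized by the Witt vector affine Grassmannian $\mathrm{Gr}$, an increasing union of perfections of projective schemes, \cite{Zhu}, \cite{BS}. The Dieudonn\'e module of $G$ over $\mathrm{Frac}(R)$ is a point of $\mathrm{Gr}\times\Spec R$. Let $Z$ be its closure. The tautological lattice on $Z$ is stable under $F$, $V$ and $O$, since this holds at the generic point.

We claim that $Z\to\Spec R$ has finite fibres. Over an algebraically closed field, a Dieudonn\'e lattice in a fibre of $\calN$ is the sum of its unit-root part and of a lattice in a simple isocrystal of slope $1/h$, with $h=d$ or $2d$. The first summand is given by a $\Z_p$-lattice in a finite-dimensional $\Q_p$-vector space. For the second, the $F$-stable lattices form a single chain $(F^i\Lambda)_{i\in\Z}$. There are countably many choices, even over an uncountable field, and the claim follows.

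Thus $Z\to\Spec R$ is the perfection of a finite morphism, and it is birational. Since $R$ is normal, it is an isomorphism. Dieudonn\'e modules classify $p$-divisible groups over perfect rings (Gabber, see \cite[Theorem D]{Lau}). Hence the pullback of $G$ extends to a $p$-divisible group $G'$ over $R$.

Finally, vector bundles on the punctured surface $\Spec R_0\setminus\{y\}$, and the maps between them, extend uniquely over $y$. So the $G[p^n]$, their transition maps and the action of $O$ extend to finite flat group schemes over $R_0$. Over $R$ these become the $G'[p^n]$, because they agree outside $y$. As $R_0\to R$ is faithfully flat, they form a $p$-divisible group.
\end{proof}

\subsection{The Hasse divisor}

\begin{cons}
Let $\omega$ be the line bundle of invariant differentials of $G$. At the generic point, the kernel of $\pi$ on the connected part of $G$ has order $r$. Since $G$ has dimension one, it is the kernel of $\Fr^f:G\to G^{(r)}$. By flatness $\pi=V_\pi\circ\Fr^f$ over $Y$, for an isogeny $V_\pi:G^{(r)}\to G$. The differential of $V_\pi$ is a section of $\omega^{r-1}$ which vanishes exactly on $D$. We write $H$ for its divisor. It is effective and non-zero, with support $D$.
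\end{cons}

\begin{lemm}\label{hasse:l}
We have $H\cdot D_i=0$ for every component $D_i$ of $D$. In particular $H^2=0$, and $R^2\le0$ for every divisor $R$ supported on $D$.
\end{lemm}
\begin{proof}
Over $D_i$ the kernel of $\pi$ is connected of order $r^2$, so it is the kernel of $\Fr^{2f}$. This gives $G^{(r^2)}\simeq G$ and $\omega^{r^2}\simeq\omega$ over $D_i$, hence $\omega\cdot D_i=0$. The last assertion is the Hodge index theorem.
\end{proof}

Let $\KS:T_Y\to\mathcal{H}om(\omega,\mathcal H/\omega)$ be the Kodaira--Spencer map of $G$, where $\mathcal H$ is the value on $Y$ of its Dieudonn\'e crystal.

\begin{lemm}\label{KS:l}
We may choose $G$ so that $\KS\ne0$.
\end{lemm}
\begin{proof}
Let $\Lambda$ be the Dieudonn\'e crystal of $G$ and let $\sigma$ denote Frobenius. If $\KS=0$, the preimage $\Lambda_1\subseteq\Lambda$ of $\omega$ is a locally free subcrystal, and $\sigma^*\Lambda_1=V(\Lambda)\simeq\Lambda$. By faithful flatness of $\sigma$, it is stable under $F$, $V$ and $O$. It corresponds to a group $G_1$ as in Proposition \ref{pdiv:p} with $G_1^{(p)}\simeq G$. The Hasse divisor of $G_1$ is $H/p$, so this can be repeated only finitely many times.
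\end{proof}

From now on $\KS\neq0$. After blowing up points of $D$ and pulling back $G$, we also assume that $D$ has simple normal crossings. This does not change $U_0$.

\subsection{The local model}\label{local:ss}

\subsubsection{}\label{model:sss}
The ring $O$ acts on $\omega$ through a homomorphism $O\to\F$. At a point $y\in D(\F)$, the group $G$ is then a formal $O$-module of dimension one and $O$-height two. Such a module is unique over $\F$, and its deformations in characteristic $p$ with this action on the Lie algebra are classified by $\F[[t]]$, \cite[\S1 and \S4]{DriEll}. One can choose the coordinates so that the universal deformation satisfies
$$[\pi](T)=g(T^r),\qquad g(T)=tT+\cdots,\qquad g(T)\equiv(\textrm{unit})\cdot T^r \bmod t .$$
Thus, over $\widehat{\calO}_{Y,y}$, the group $G$ is its pullback by a map $t\mapsto\varphi_y$, and $\varphi_y$ is an equation of $H$.

The universal first-order deformation remains non-trivial after forgetting the action of $O$, by rigidity of homomorphisms. Its Kodaira--Spencer class is therefore non-zero. Consequently, for a vector field $\partial$ near $y$, the ideal of the zero scheme of $\KS(\partial)$ in $\widehat{\calO}_{Y,y}$ is generated by $\partial\varphi_y$.

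\subsubsection{}
Put $K:=\F((t))$. The Tate module of the \'etale part of the universal deformation over $K$ is free of rank one over $O$. It gives a character $u_K:\Gal(K^{\mathrm{sep}}/K)\to O^\times$. Let $\Xi$ be the group of continuous characters $O^\times\to\Qlbar^\times$ of finite order, and $\Xi_k$ the subgroup of those trivial on $1+\pi^kO$. For $\chi\in\Xi$ we put $w(\chi):=\Sw(\chi\circ u_K)$.

\begin{lemm}\label{Igusa:l}
The character $u_K$ is surjective. We have $w(\chi)\le2r^k$ for $\chi\in\Xi_k$, and only finitely many $\chi\in\Xi$ have $w(\chi)$ below a given bound.
\end{lemm}
\begin{proof}
Let $g_j$ be obtained from $g$ by raising its coefficients to the power $r^{j-1}$, so that $[\pi^k](T)=g_1\circ\dots\circ g_k(T^{r^k})$. Since $g_j$ is a homomorphism of formal groups, its derivative is $t^{r^{j-1}}$ times a unit. Choose $y_1\ne0$ with $g_1(y_1)=0$, and $y_j$ with $g_j(y_j)=y_{j-1}$, all of positive valuation. By Weierstrass preparation these are separable Eisenstein equations, of degrees $r-1,r,r,\dots$ The element $y_k$ is the $r^k$-th power of a point of exact order $\pi^k$. Thus $K_k:=K(y_k)$ is the field cut out by $u_K$ modulo $\pi^k$. Its degree is the order of $(O/\pi^k)^\times$, which proves the surjectivity.

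The different of $K_k/K$ has $t$-adic valuation at most $1+r+\dots+r^{k-1}\le r^k$. This valuation is $\int_{-1}^\infty(1-1/\#I^w)\,dw$, where $I^w$ is the upper ramification filtration of $\Gal(K_k/K)$. Hence every break is at most $2r^k$. Finally, by the Hasse--Arf theorem, the characters with bounded conductor factor through a quotient of $O^\times$ of finite exponent, and such a quotient is finite.
\end{proof}

\section{The cohomology of the Igusa tower}\label{igusa:s}

The unit-root part of $\calN_0$ on $U_0$ has rank one over $E_v$. It corresponds to a character
$$u:\pi_1(U_0)\to O^\times ,$$
which we normalize so that its restriction to $\pi_1(U)$ is the action on the Tate module of the \'etale part of $G$. For $\chi\in\Xi$, let $\calL_\chi$ be the sheaf of rank one defined by $\chi\circ u$. Over $\widehat{\calO}_{Y,y}[1/\varphi_y]$ it is the pullback of $\chi\circ u_K$. We write $j:U\hookrightarrow Y$ for the inclusion, $e_c$ for the Euler characteristic with compact support, and $h^i$, $h^i_c$ for the dimensions of cohomology groups of $U$. The letters $c_1,c_2,\dots$ denote positive constants which depend only on the data fixed so far.

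\subsection{Euler characteristics}

\begin{theo}[Kato]\label{Kato:t}
Let $Y$ be a smooth projective surface over $\F$, let $U$ be the complement of a simple normal crossing divisor $D=\sum D_i$, and let $\calL$ be a lisse sheaf of rank one and finite order on $U$. If $R=\sum\Sw_{D_i}(\calL)D_i$, then
$$e_c(U,\calL)\le e_c(U,\Qlbar)+R\cdot(R+K_Y+D).$$
\end{theo}
\begin{proof}
This is contained in \cite[\S4--5]{Kato94}. Let us recall how. Equality holds when $\calL$ is clean (see also \cite{KS}), and $\calL$ becomes clean after finitely many blow-ups at closed points of the boundary, \cite[Theorem 4.1]{Kato94}. After one blow-up, the new Swan divisor is the pullback of $R$ minus $n$ times the exceptional curve, for an integer $n$. The number $R\cdot(R+K_Y+D)$ decreases by $n^2$ if the centre is a double point of $D$, and by $n(n-1)$ otherwise.
\end{proof}

\begin{prop}\label{euler:p}
For every $\chi\in\Xi_k$ we have $e_c(U,\calL_\chi)\le c_1r^k$.
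\end{prop}
\begin{proof}
Let $y\in D_i$ be a smooth point of $D$, with formal coordinates $x_1,x_2$ in which $D_i$ is $x_1=0$. The conductor $\Sw_{D_i}$ can be computed over $\F((x_2))((x_1))$, because this extension has ramification index one and separable residue extension, \cite[\S6]{Kato89}. There $\calL_\chi$ is the pullback of $\chi\circ u_K$ by a map of ramification index $m_i$, the multiplicity of $D_i$ in $H$. By the definition of $\Sw$ through pole orders of Witt vectors and by Lemma \ref{Igusa:l},
$$\Sw_{D_i}(\calL_\chi)\le m_iw(\chi)\le2m_ir^k .$$
Thus $R\cdot(K_Y+D)$ is bounded by a constant multiple of $r^k$. By Lemma \ref{hasse:l} we have $R^2\le0$, and we conclude by Theorem \ref{Kato:t}.
\end{proof}

\subsection{The boundary}
We now bound the difference between $H^1$ and $H^1_c$.

\begin{lemm}\label{arc:l}
Let $K'/K$ be a separable extension of degree $m$ whose different has exponent $m'$. If $w(\chi)>m'$, then $\dt(\chi\circ u_K|_{K'})=m(w(\chi)+1)-m'$.
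\end{lemm}
\begin{proof}
For a character $\psi$ over $K'$, the induction formula for conductors reads $\dt(\mathrm{Ind}\,\psi)=\dt(\psi)+m'$. In particular, the breaks of $\mathrm{Ind}\,1$ are at most $m'$. If $\psi$ is the restriction of $\chi\circ u_K$, then $\mathrm{Ind}\,\psi=(\chi\circ u_K)\otimes\mathrm{Ind}\,1$ has rank $m$ and all its breaks are equal to $w(\chi)$.
\end{proof}

\begin{prop}\label{boundary:p}
For all but finitely many $\chi\in\Xi$, the sheaf $\calL_\chi$ is wildly ramified along every component of $D$ and
$$h^1(\calL_\chi)\le h^1_c(\calL_\chi)+c_2 .$$
\end{prop}
\begin{proof}
Fix a tangent vector $\xi$ at a point of $U$ with $\KS(\xi)\ne0$. By Bertini's theorem, through any point of $D$ there passes a smooth irreducible curve tangent to $\xi$. A local equation of this curve gives a neighbourhood $Y'$ of the point and a smooth map $z:Y'\to\A^1$ with the following property: both $H\cap Y'$ and the zero scheme $Z$ of $\KS$ on the relative tangent bundle are quasi-finite over $\A^1$. We cover $D$ by finitely many such charts.

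Consider one of them. For a geometric point $y$ of $D\cap Y'$, let $m(y)$ and $m'(y)$ be the lengths at $y$ of the fibres of $H$ and $Z$ over $\A^1$. These are constructible functions, so they are bounded. By Lemma \ref{Igusa:l}, after discarding finitely many $\chi$, we have $w(\chi)>m'(y)$ for every $y$ in every chart.

Let $y$ be a closed point. By \S\ref{model:sss}, the function $\varphi_y$ makes the local field at $y$ of the fibre of $z$ a separable extension of $K$, of degree $m(y)$ and with different of exponent $m'(y)$. By Lemma \ref{arc:l}, the restriction of $\calL_\chi$ to this fibre satisfies
\begin{equation}\label{dt:eq}
\dt_y=m(y)(w(\chi)+1)-m'(y).
\end{equation}
The function $y\mapsto\dt_y$ is constructible, \cite[Th\'eor\`eme 2.1.1]{Laumon}, so the formula also holds at the geometric generic points of $D\cap Y'$. Since $\dt_y>1$, the sheaf is wildly ramified along every component of $D$. Therefore $j_*\calL_\chi=j_!\calL_\chi$ and $R^1j_*\calL_\chi$ has finite support. By the Leray spectral sequence, it is enough to bound $\sum_y\dim(R^1j_*\calL_\chi)_y$.

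Let $R\Phi$ denote the vanishing cycles of $z$. The formula of Deligne and Laumon, \cite[Th\'eor\`eme 5.1.1]{Laumon}, says that
$$\dim R^1\Phi(j_!\calL_\chi)_y=\sum_{y'}\dt_{y'}-\dt_y ,$$
where $y'$ runs over the points of the geometric generic fibre of the henselization of $D$ at $y$. Since $H\cap Y'$ is flat over $\A^1$, we have $m(y)=\sum_{y'}m(y')$. So the terms of \eqref{dt:eq} involving $w(\chi)$ cancel, and this dimension is
$$m'(y)-\sum_{y'}m'(y').$$
It does not depend on $\chi$. It is zero for all but finitely many $y$, because for a general $y$ there is a single $y'$ and $m'(y)=m'(y')$.

The intermediate extension of $\calL_\chi[2]$ is $(\tau_{\le1}Rj_*\calL_\chi)[2]$. This gives an exact sequence of perverse sheaves
$$0\to R^1j_*\calL_\chi\to j_!\calL_\chi[2]\to j_{!*}\calL_\chi[2]\to0 .$$
The functor $R\Phi[-1]$ is exact on perverse sheaves, \cite[\S4]{Ill}, and it is the identity on those supported at $y$. Hence $\dim(R^1j_*\calL_\chi)_y\le\dim R^1\Phi(j_!\calL_\chi)_y$. Summing over $y$ and over the charts gives the bound.
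\end{proof}

\subsection{Counting points}

\begin{lemm}\label{few:l}
Let $Q=q^n$. As $x$ runs over $U_0(\F_Q)$, the value $u(F_x)$ of $u$ on the $Q$-Frobenius at $x$ ranges over a set of at most $c_3Q^{1/2}$ elements.
\end{lemm}
\begin{proof}
Let $a\in E$ be the trace of $F_x$ on $\calE_0$. Up to inversion, and up to a factor which depends only on $n$, the number $u(F_x)$ is the root of $T^2-aT+1$ of negative valuation at $v$. It is enough to count the possible values of $a$.

Let $\mathfrak p$ be the prime ideal of $v$. By Proposition \ref{slopes:p}.(i), $a$ lies in $\mathfrak p^{-i}$, where $i$ is the largest integer with $r^i\le Q^{1/2}$. Moreover all the complex conjugates of $a$ have absolute value at most $2$. The group $\mathfrak p^{-i}$ is a union of $r^i$ cosets of $\calO_E$. Two values of $a$ in the same coset differ by an integer of $E$ whose conjugates are bounded by $4$, and there are finitely many of those.
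\end{proof}

\begin{theo}\label{H1:t}
There are infinitely many $\chi\in\Xi$ such that $H^1_c(U,\calL_\chi)\ne0$.
\end{theo}
\begin{proof}
Suppose not. By Proposition \ref{boundary:p} and Poincar\'e duality, there is a finite set $\Sigma\subseteq\Xi$ such that every $\chi\notin\Sigma$ satisfies
$$h^0_c(\calL_\chi)=h^1_c(\calL_\chi)=h^4_c(\calL_\chi)=0,\qquad h^3_c(\calL_\chi)=h^1(\calL_{\chi^{-1}})\le c_2 .$$
If moreover $\chi\in\Xi_k$, Proposition \ref{euler:p} gives $h^2_c(\calL_\chi)\le c_1r^k+c_2$. For $Q=q^n$, put
$$S(\chi):=\sum_{x\in U_0(\F_Q)}\chi(u(F_x)).$$
By the trace formula and \cite[Th\'eor\`eme 3.3.1]{Weil2}, we have $|S(\chi)|\le c_4(r^kQ+Q^{3/2})$ for $\chi\in\Xi_k\setminus\Sigma$. For $\chi\in\Sigma$ we use the trivial bound $|S(\chi)|\le\#U_0(\F_Q)$.

Let $P$ be the number of pairs $x,x'\in U_0(\F_Q)$ with $u(F_x)\equiv u(F_{x'})$ modulo $\pi^k$. By orthogonality of characters, and since $\#\Xi_k\ge r^k/2$,
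$$P=\frac1{\#\Xi_k}\sum_{\chi\in\Xi_k}|S(\chi)|^2\le c_5\left(r^{-k}Q^4+r^{2k}Q^2+Q^3\right).$$
Choose $k$ with $Q^{5/8}\le r^k<rQ^{5/8}$. Then $P\le c_6Q^{27/8}$.

On the other hand, Lemma \ref{few:l}, the Cauchy--Schwarz inequality and the Lang--Weil estimate give, for large $n$,
$$P\ge\frac{\#U_0(\F_Q)^2}{c_3Q^{1/2}}\ge c_7Q^{7/2}.$$
Since $27/8<7/2$, this is a contradiction for large $n$.
\end{proof}

\subsection{The fibration}

\begin{theo}\label{surface:t}
Under the assumptions of Notation \ref{surface:n}, the surface $Y$ has an $\calE$-fibration.
\end{theo}
\begin{proof}
By Proposition \ref{boundary:p} and Theorem \ref{H1:t}, there is a $\chi$ such that $\calL_\chi$ is ramified along every component of $D$ and
$$H^1(Y,j_*\calL_\chi)=H^1_c(U,\calL_\chi)\ne0 .$$
Let $V\to Y$ be the normalization of $Y$ in the connected cyclic cover of $U$ cut out by $\calL_\chi$. Let $\gamma$ be a generator of its Galois group, $n$ its order, and $\Psi_n$ the $n$-th cyclotomic polynomial. The space $H^1(Y,j_*\calL_\chi)$ is an eigenspace of $\gamma$ on $H^1(V,\Qlbar)$ for a primitive $n$-th root of unity.

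Since $V$ is normal and projective, there is an Albanese morphism $V\to\Alb V=(\mathrm{Pic}^0_{V,\mathrm{red}})^\vee$, which is an isomorphism on $H^1$. Hence
$$A:=\Alb V/\Psi_n(\gamma)\Alb V$$
is not zero, and the induced map $a:V\to A$ is not constant. For every $\gamma^i\ne1$, the endomorphism $1-\gamma^i$ of $A$ is an isogeny. As $a$ commutes with $\gamma^i$ up to a translation, it maps the fixed locus of $\gamma^i$ to a finite set. Each component of the preimage of $D$ is fixed pointwise by its inertia group, which is not trivial. So $a$ contracts all these components.

Let $H_V$ be the pullback of $H$ and $\theta$ the pullback of an ample class on $A$. We have $\theta\cdot H_V=0$ and $H_V^2=0$, with $H_V$ effective and non-zero. By the Hodge index theorem $\theta^2$ is not positive, hence the image of $a$ is a curve. Let $f:V\to C$ be the Stein factorization. All but finitely many of its fibres map to $U$.

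After a purely inseparable base change of $C$ and a normalization, which do not change the \'etale sites, the general fibres of $f$ are smooth. By Lemma \ref{ordinary-curve:l} the sheaf $\calE$ is trivial on them. By proper base change $f_*\calE$ has generic rank two, so $\calE$ is trivial on the geometric generic fibre. Thus $f$ is an $\calE$-fibration by Lemma \ref{fib:l}.(ii), and $Y$ has one by Lemma \ref{alteration:l}.
\end{proof}

\section{Geometric origin and companions}\label{proofs:s}

\subsection{The factorization theorem}

\subsubsection{Proof of Theorem \ref{main:t}}
After a twist, $\det\calE_0$ has finite order and $\calE_0$ is \'etale. The image of $\pi_1(X_0)$ is a compact $\ell$-adic Lie group, so it has a torsion-free open normal subgroup. Let $X'_0\to X_0$ be the corresponding Galois cover and $\Gamma$ its group.

Every connected component of $X'$ has an $\calE$-fibration. This is clear in dimension one. In higher dimension, choose a smooth projective alteration of the component, \cite{dJ96}, and in it a smooth surface which is an iterated smooth hyperplane section. Over a finite extension of $\Fq$, the surface satisfies the assumptions of Notation \ref{surface:n}. We apply Theorem \ref{surface:t}, Lemma \ref{lefschetz:l} and Lemma \ref{alteration:l}.

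By uniqueness, the union $f':X'\to C$ of these fibrations is equivariant for $\Gamma$ and for $\Gal(\F/\Fq)$. It descends to a $\Gamma$-equivariant morphism $f'_0:X'_0\to C_0$. The sheaf $\calG_0:=f'_{0*}\calE_0$ is $\Gamma$-equivariant and lisse, and $f_0'^*\calG_0\to\calE_0$ is an isomorphism, as one checks over $\F$. It remains to take the quotient by $\Gamma$ and to undo the twist.\qed

\begin{rema}\label{sharp:r}
Let $X_0$ be a good reduction of a compact Shimura surface attached to a totally indefinite quaternion algebra over a real quadratic field $E$. It carries a sheaf of rank two with geometric monodromy group $\SL_2$ and with $\tau_x\in E$. By Theorem \ref{known:t}.(i), $\Nm\mathfrak d_E(\tau_x)\le q_x^2$. Its finite \'etale covers lift to characteristic zero, where they are quotients of the bidisk by irreducible lattices, so their first Betti number is zero. None of them maps onto a curve of positive genus. Thus the strict inequality in Definition \ref{small:d} is needed.
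\end{rema}

\subsection{Proofs of the corollaries}

\subsubsection{Proof of Corollary \ref{origin:c}}
Geometric origin can be checked after shrinking the variety and after an alteration. If the geometric monodromy group does not contain $\SL_2$, it is finite and the result is clear. Otherwise we may assume that the variety is affine and that $\det\calE_0=\Qlbar(-1)$. If there is no alteration after which $\calE_0$ extends to a smooth projective compactification, the main theorem of \cite{KP2} says that, over a dense open subset, $\calE_0$ is a summand of the first cohomology of an abelian scheme. If there is one, Theorem \ref{main:t} shows that after a further finite \'etale cover $\calE_0$ is the pullback of an irreducible sheaf on a curve by a dominant map. That sheaf has geometric origin by \cite{Laf}.\qed

\subsubsection{Proof of Corollary \ref{companions:c}}
Write $\calE_0\simeq f_0^*\calG_0$ as in Theorem \ref{main:t}. The stack $[C_0/\Gamma]$ is smooth, of finite presentation and separated. Lisse sheaves on such stacks have lisse companions, \cite[Theorem 0.2]{Zheng}. The pullback by $f_0$ of a companion of $\calG_0$ is lisse on $X_0$ and compatible with $\calE_0$ at every closed point, singular or not.\qed

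\end{document}
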